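# Intervals, Polyhedra and the Limits of Games for Systems of Fixpoint Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abstract interpretation replaces the fixpoint equations of a program by equations over a simpler domain. Over numerical domains these are usually solved only approximately, by widening. Games have been the main hope for solving them exactly, and the relevant games have recently been shown to be solvable in polynomial time. We prove that exact solving is nevertheless out of reach for the classical numerical domains. For intervals, deciding whether the least solution proves a program safe is NP-complete, over the integers and over the reals. Three variables, one loop and a single assignment $p:=p+p$ suffice, with no division or rounding. Unless P = NP, no sound polynomial-time analyser of any kind is as precise as exact interval analysis. The construction also shows that max-closed semilinear constraints are NP-complete, and it leads to a dichotomy: in the presence of minima, maxima and shifts, piecewise affine operations are tractable if they are all non-expansive, and NP-hard otherwise. For convex polyhedra, the existence of an invariant proving safety is undecidable, already for five-variable affine programs whose only guard is the assertion to be proved.

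## 1 Introduction

Many verification problems amount to solving a system of fixpoint equations over a complete lattice. The reachable states of a program, for instance, are the least solution of a system with one equation for each location. Since this system can rarely be solved, abstract interpretation [7] transfers it to a simpler domain. The two classical numerical domains are intervals [7] and convex polyhedra [8]. Zones, octagons [20] and templates [23] lie between them.

Baldan, König and Padoan [1] develop this approach for systems mixing least and greatest fixpoints. They define the best abstraction of a system and characterise solutions, over any complete lattice, by a parity game. For equations over the reals, they ask when the solution can be computed exactly, or at least approximated with a guarantee. Behind this lies a basic question: *once a system has been abstracted, can the abstract system be solved?*

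The number of evaluations needed is at most quasipolynomial in the size of a finite basis and the number of equations [16]. Numerical domains, however, have infinite or exponentially large bases. For intervals, polynomial algorithms are known when variables are compared only with constants [25, 12]. Comparisons between variables can be handled by strategy iteration [6, 14], but with no polynomial bound. Gawlitza and Seidl [15] showed that the general problem is at least as hard as solving parity games. To our knowledge, its complexity has remained open.

The obstacle posed by games has now disappeared. Fixpoints of contractions in the maximum norm can be approximated in polynomial time [9], and this covers parity, mean-payoff and simple stochastic games (see [5]). One might expect exact interval analysis to follow.

Our first result is that it does not: exact interval analysis is NP-complete (§4). It is even NP-hard to tell programs that intervals prove safe from programs that really fail. Hence the lower bound applies to every more precise domain and to every sound method. The construction also settles a question of Bodirsky and Mamino [3] on max-closed semilinear constraints.

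We then locate the boundary between the tractable and the hard systems (§5). Take equations built from minima, maxima and shifts, and add finitely many monotone piecewise affine operations. If all of them are non-expansive, least solutions can be computed exactly in polynomial time. Otherwise they are NP-hard to approximate within some constant. This answers the question of [1] for least fixpoints of this form.

Finally we turn to convex polyhedra (§6). Monniaux [21] proved that the existence of a polyhedral invariant is undecidable when a quadratic guard is allowed, and asked about the linear case. We prove undecidability for affine programs with no guards apart from the assertion.

Proofs are in the appendix. Only the tractable half of the dichotomy relies on [9].

## 2 Preliminaries and Notation

A *pre-fixpoint* of a monotone function $f$ on a complete lattice is an element $l$ with $f(l)\sqsubseteq l$. By the Knaster–Tarski theorem, the least fixpoint $\mu f$ is also the least pre-fixpoint. We only need systems $\boldsymbol x=_\mu\boldsymbol f(\boldsymbol x)$ of least fixpoint equations, whose *solution* is $\mu\boldsymbol f$ in the product lattice. These are special cases of the systems in [1], so the lower bounds carry over.

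Throughout, $D$ is either $\mathbb Z$ or $\mathbb R$, and $\overline D$ is the complete lattice $D\cup\{\pm\infty\}$. Numbers in the input are written in binary. We write $\|\cdot\|$ for the maximum norm. A function $f$ is *non-expansive* if $\|f(x)-f(y)\|\le\|x-y\|$ for all $x,y$.

Let $A$ and $B$ be disjoint sets of inputs. It is *NP-hard to separate $A$ from $B$* if a polynomial-time reduction maps the positive instances of an NP-complete problem into $A$ and the negative ones into $B$. The sets are *recursively inseparable* if no decidable set contains $A$ and avoids $B$.

A tuple $\boldsymbol w=(w_1,\dots,w_n)$ of positive integers is *balanced* if $\sum_i\varepsilon_iw_i=0$ for some $\boldsymbol\varepsilon\in\{-1,1\}^n$. Deciding this is the NP-complete problem PARTITION [18].

## 3 Programs as Systems of Fixpoint Equations

We fix a small programming model and say what it means for an abstract domain to prove a program safe.

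**Definition 3.1 (program).** A *program* has variables $x_1,\dots,x_k$ ranging over $D$ and a finite graph of locations, including $\mathit{init}$ and $\mathit{err}$. Each edge carries either

- an *assignment* $x_i:=c_0+\sum_jc_jx_j$, or
- a *guard* $x_i\le x_j+c$, $x_i\le c$ or $x_i\ge c$,

where all constants are integers. Executions start at $\mathit{init}$ with arbitrary values. The program is *safe* if no execution reaches $\mathit{err}$. It is a *difference program* if all assignments have the form $x_i:=c$ or $x_i:=x_j+c$.

Let $\mathit{post}_t$ be the image under the statement on edge $t$. The reachable states are the solution of the following system over $\mathbf 2^{D^k}$:

$$X_\ell\ =_\mu\ I_\ell\ \cup\bigcup_{t\,:\,\ell'\to\ell}\mathit{post}_t(X_{\ell'}).\tag{1}$$

Here $I_{\mathit{init}}=D^k$ and all other $I_\ell$ are empty.

**Definition 3.2 (provability).** Let $\mathcal A$ be a family of subsets of $D^k$. An *$\mathcal A$-invariant* is a pre-fixpoint of (1) with all components in $\mathcal A$. The program is *provable by $\mathcal A$* if it has an $\mathcal A$-invariant that is empty at $\mathit{err}$.

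*Boxes*, i.e., products of intervals, are defined by conjunctions of constraints $\pm x_i\le c$ with $c\in D$. *Zones* also allow constraints $x_i-x_j\le c$. *Polyhedra* are defined by finitely many non-strict linear inequalities with rational coefficients.

Boxes and zones are closed under arbitrary intersections, so they determine Galois insertions. The least $\mathcal A$-invariant is then the solution of the best abstraction of (1) in the sense of [1]. Thus provability by boxes is precisely the verdict of interval analysis without widening.

**Example 3.3 (sorting two variables).** Consider the following fragment, where `assume` denotes a guard.

```
Sort:  either { assume q <= p }
       or     { assume p <= q;  r := p;  p := q;  q := r }
```

It replaces $(p,q)$ by $(\max(p,q),\min(p,q))$. Start from the box $p\le P,\ q\le Q$. The first branch gives $p\le P,\ q\le\min(P,Q)$. The second gives $p\le Q,\ q\le\min(P,Q)$. Both boxes are contained in
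$$p\le\max(P,Q),\qquad q\le\min(P,Q).$$
So interval analysis treats the upper bounds just as the program treats the values.

Invariants can be guessed, which gives an upper bound.

**Lemma 3.4 (membership in NP).** *Provability by boxes is in NP. For difference programs, so is provability by zones.*

## 4 Intervals

We first build a small monotone function with exponentially many fixpoints at prescribed positions. Combining two such functions gives a hard equation, which we then realise as the abstraction of a program.

### 4.1 Folds

The absolute value is not monotone. However, sorting the pair $(m+t,m-t)$ is a monotone operation on pairs, and it replaces $t$ by $|t|$ while leaving $m$ unchanged.

**Definition 4.1 (fold).** The *fold* by $c$ is the function
$$S_c(p,q)=\big(\max(p,q)-c,\ \min(p,q)+c\big).$$
For $\boldsymbol a=(a_1,\dots,a_n)$, let $G_{\boldsymbol a}(p,q)$ be the larger component of $(S_{a_n}\circ\dots\circ S_{a_1})(p,q)$, and let
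$$F_{\boldsymbol a}(x)=G_{\boldsymbol a}(x+x,\,0).$$

Both functions are monotone, and $G_{\boldsymbol a}$ is non-expansive. Call a tuple $\boldsymbol a$ of positive integers *steep* if $a_i>a_{i+1}+\dots+a_n$ for all $i$. Write
$$\mathrm{Sum}(\boldsymbol a)=\Big\{\textstyle\sum_i\varepsilon_ia_i\ \Big|\ \boldsymbol\varepsilon\in\{-1,1\}^n\Big\}.$$

**Lemma 4.2 (fixpoints of folds).** *Let $\boldsymbol a$ be steep. Then $F_{\boldsymbol a}(x)=x+\delta_{\boldsymbol a}(x)$ for $x\in\mathbb R$, where $\delta_{\boldsymbol a}$ is non-negative, non-expansive, integer-valued on integers, and zero exactly on $\mathrm{Sum}(\boldsymbol a)$.*

### 4.2 A Hard Equation

Given positive integers $w_1,\dots,w_n$, put
$$W=\sum_iw_i,\qquad b_i=2^{n-i}W,\qquad a_i=b_i+w_i,\qquad N=\sum_ia_i=2^nW.$$
Consider the equation over $\overline D$
$$x\ =_\mu\ \max\big(-N,\ F_{\boldsymbol a}(x),\ F_{\boldsymbol b}(x)\big).\tag{2}$$
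By Lemma 4.2, iteration can only stop at a common fixpoint of the two functions. The numbers $b_i$ force the signs in the two sums to agree.

**Theorem 4.3 (solution of the equation).** *The tuples $\boldsymbol a$ and $\boldsymbol b$ are steep. The set $Z=\mathrm{Sum}(\boldsymbol a)\cap\mathrm{Sum}(\boldsymbol b)$ is non-empty iff $\boldsymbol w$ is balanced. In that case the solution of (2) is $\min Z\in[-N,0]$. Otherwise it is $+\infty$.*

Naming the intermediate values turns (2) into a system of $O(n)$ equations. One of them has the form $x=_\mu y+y$. All others have a right-hand side $c$, $y+c$, $\min(y,z)$ or $\max(y,z)$. These are among the integer equations of [14].

**Example 4.4 (two small instances).** For $\boldsymbol w=(1,1)$ we have $\boldsymbol a=(5,3)$ and $\boldsymbol b=(4,2)$. The two sets of sums are $\{\pm8,\pm2\}$ and $\{\pm6,\pm2\}$. Kleene iteration passes through $-8,-6,-4$ and stops at $-2$. For $\boldsymbol w=(1,2)$ the sets are $\{\pm12,\pm2\}$ and $\{\pm9,\pm3\}$, and the iteration diverges.

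The construction also gives an unconditional lower bound. Suppose that a method starts at $-N$, selects one of $F_{\boldsymbol a},F_{\boldsymbol b}$ in each round, and advances at most to the next fixpoint of that function. Iteration over strategies for the maxima [14] is of this kind. Every point of $[-N,0]$ is followed within distance $4W$ by a fixpoint of each function. Hence at least $2^{n-2}$ rounds are needed whenever $\boldsymbol w$ is not balanced.

A relation is *max-closed* if it is preserved by componentwise maxima. Bodirsky and Mamino [3] observed that satisfiability of max-closed semilinear constraints is at least as hard as solving mean-payoff games. They left open whether it lies in NP ∩ coNP.

**Corollary 4.5 (max-closed constraints).** *Over $\mathbb Q$, satisfiability of conjunctions of the max-closed constraints*
$$x=1,\qquad x=-1,\qquad x\le y+z,\qquad x\le\max(y,z)$$
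*is NP-complete.*

### 4.3 From Equations to Programs

Let `Fold(a)` be the loop-free fragment

```
Sort; p := p - a_1; q := q + a_1;  ...  Sort; p := p - a_n; q := q + a_n;  Sort
```

which leaves $G_{\boldsymbol a}(p,q)$ in $p$. Let $\Pi_{\boldsymbol w}$ be the program

```
p := -N;
loop {
  assert p <= 0;
  p := p + p;  q := 0;
  either Fold(a) or Fold(b)
}
```

The assertion stands for an edge from the loop head to $\mathit{err}$ with guard $p\ge1$. By Example 3.3, equation (2) governs both the upper bound on $p$ and the values that $p$ can really attain.

**Theorem 4.6 (intervals and zones).** *Let $D$ be $\mathbb Z$ or $\mathbb R$.*

1. *Provability by boxes is NP-complete. It is NP-hard to separate programs provable by boxes from unsafe programs. This holds even for programs with three variables and one loop that are difference programs except for one assignment $p:=p+p$.*
2. *For difference programs, provability by zones is NP-complete. It is NP-hard to separate three-variable difference programs provable by zones from unsafe ones.*

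Large constants are not essential in (1) if more additions are allowed. Each constant can be built in $r$ by statements $r:=r+r$ and $r:=r\pm1$, which boxes track exactly.

Since the negative instances are unsafe, changing the domain or the method does not help.

**Corollary 4.7 (no efficient analyser matches intervals).** *Unless P = NP, no polynomial-time algorithm accepts only safe programs and accepts all programs provable by boxes. Moreover, provability is NP-hard for every domain containing the boxes with integer bounds.*

## 5 A Dichotomy for Equations over the Reals

Equation (2) has just one gate that is not non-expansive. We now show that any operation failing to be non-expansive can take its place, however slight the failure.

An *operation* is a continuous monotone function $g\colon\mathbb R^k\to\mathbb R$ that is piecewise affine. By this we mean that $\mathbb R^k$ is covered by finitely many full-dimensional polyhedra, on each of which $g$ is affine with rational coefficients.

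**Definition 5.1 ($\mathcal O$-system).** Let $\mathcal O$ be a finite set of operations. An *$\mathcal O$-system* is a system $\boldsymbol x=_\mu\boldsymbol f(\boldsymbol x)$ over $[0,1]$, where $\boldsymbol f$ is given by an acyclic circuit over $\mathbb R$ whose outputs are truncated to $[0,1]$. The gates are rational constants, $\min$, $\max$, shifts $y\mapsto y+c$ with $c\in\mathbb Q$, and members of $\mathcal O$.

For the tractable case we use the following recent result of OpenAI, as presented by Fearnley.

**Theorem 5.2 (contractions [9, Theorem 4.1]).** *Let $f\colon[0,1]^m\to[0,1]^m$ be a contraction with factor $\lambda<1$ in the maximum norm, given by an evaluation oracle. A point $y$ with $\|f(y)-y\|\le\varepsilon$ can be found in time polynomial in $m$ and the binary lengths of $\lambda$ and $\varepsilon$.*

**Theorem 5.3 (dichotomy).** *Let $\mathcal O$ be a finite set of operations.*

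1. *If all members of $\mathcal O$ are non-expansive, the solution $\boldsymbol s$ of an $\mathcal O$-system can be computed exactly in polynomial time.*
2. *Otherwise, deciding whether $s_1\le\frac12$ is NP-complete. Moreover, for some $\kappa>0$ depending only on $\mathcal O$, it is NP-hard to separate $s_1\le\frac12$ from $s_1\ge\frac12+\kappa$, even for a single equation.*

**Example 5.4 (averages and sums).** Convex combinations, which describe probabilistic choice, fall under (1). Addition, multiplication by $1.001$ and the Łukasiewicz disjunction $\min(x+y,1)$ each fall under (2).

## 6 Convex Polyhedra

Polyhedra do not form a complete lattice, and a least invariant need not exist. Provability is still semi-decidable, since candidate invariants can be enumerated and checked. The analogue of Theorem 4.6 is the following.

**Theorem 6.1 (polyhedra).** *Let $D$ be $\mathbb Z$ or $\mathbb R$. Consider programs with five variables whose only guard is on a single edge to $\mathit{err}$. Among these, the programs provable by polyhedra and the unsafe programs are recursively inseparable. In particular, provability by polyhedra is undecidable.*

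We start from a deterministic two-counter machine $M$, run on zero counters, with final states $\mathit{acc}$ and $\mathit{rej}$. The machines reaching $\mathit{acc}$ and those reaching $\mathit{rej}$ are recursively inseparable, since such machines simulate Turing machines [19].

As in [19], encode the counters by $n=2^{c_1}3^{c_2}$. The machine then consists of *rules* $t=(s,d,r,a,s')$ with the following meaning:

> in state $s$, if $n=dj+r$ for some $j\in\mathbb N$, set $n$ to $aj+r$ and go to $s'$.

For $\pi\in\{2,3\}$, an increment has $(d,r,a)=(1,0,\pi)$ and a successful decrement has $(\pi,0,1)$. A successful zero test is given by the rules with $(\pi,r,\pi)$ for $0<r<\pi$. Thus $1\le a,d\le3$ and $0\le r<d$. Initially $n=1$.

**Definition 6.2 (program of a machine).** The program $\Pi_M$ has variables $x,y,X,Y,e$. Its main locations are the states and the rules of $M$. It first sets $(x,y,X,Y,e)=(1,0,1,0,0)$ and goes to the initial state. Each rule $t=(s,d,r,a,s')$ gives three *steps*, which assign the following values.

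| Step | $e$ | $X$ | $Y$ | $x$ | $y$ |
|---|---|---|---|---|---|
| enter, $s\to t$ | $32e$ | $X-2rx+r^2$ | $r^2$ | $x-r$ | $r$ |
| repeat, $t\to t$ | $32e$ | $X-2dx+d^2$ | $Y+2ay+a^2$ | $x-d$ | $y+a$ |
| leave, $t\to s'$ | $32(e+X)$ | $Y$ | $0$ | $y$ | $0$ |

The assignments of a step are performed from left to right, which has the same effect as performing them simultaneously. Finally, there is an edge from $\mathit{rej}$ to $\mathit{err}$ with guard $e\le0$.

The variables $X$ and $Y$ hold the squares of $x$ and $y$. The program guesses a rule and a quotient $j$, and a wrong guess makes $e$ positive for ever.

The difficulty is that a polyhedron cannot express $X=x^2$. An invariant may therefore contain spurious points with $X<0$, which could cancel an earlier penalty. The factor $32$ prevents this. After a wrong guess, $e$ outgrows all other variables, so the squares need to be tracked exactly for finitely many further steps only.

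## 7 Conclusion

The game of [1] characterises the solution of every system, and for lattices with small bases such games lead to efficient algorithms. Our results show how far this extends to numerical abstractions. Unless P = NP, no combination of games, local exploration and up-to techniques solves interval equations in polynomial time. For polyhedra, no terminating analyser is both sound and complete relative to the domain.

The closest earlier lower bounds for intervals have other causes. Bordeaux et al. [4] proved NP-completeness of integer bound propagation for linear constraints. Their argument depends on division with rounding, which is absent from the equations of [14] and has no counterpart over the reals. Gawlitza and Monniaux [13] obtain hardness for template analysis when one abstract step summarises exponentially many paths. In Theorem 4.6 every abstract step is trivial to evaluate. Repeated folding is a known way of producing exponentially many affine pieces in neural networks [22], and a related use of minima and maxima occurs in priced timed games [10]. Here the fold preserves the mean of a pair, which lets us prescribe the fixpoints of a monotone function.

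The tractable half of Theorem 5.3 is a consequence of [9], by the usual technique of discounting and rounding (see, e.g., [5]). Our contribution there is the converse.

For polyhedra, the idea of taking the convex hull of a terminating computation is due to Monniaux [21]. Fijalkow et al. [11] proved undecidability for finite unions of polyhedra and unguarded affine programs, which does not cover convex invariants. Maintaining squares by linear updates, in order to turn equality tests into inequalities, is a standard device for weighted and probabilistic automata (see, e.g., [2]). We claim no priority for the variant of Theorem 6.1 in which arbitrary linear guards are allowed. The statement proved here needs none, and it contrasts with the computability of strongest algebraic invariants for unguarded affine programs [17].

Two questions remain. One is the least number of variables for which provability by polyhedra is undecidable. The other is whether Theorem 5.3 extends to a classification without arbitrary shifts, where a change of coordinates may make an expansive operation non-expansive.

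## References

1. P. Baldan, B. König, T. Padoan. Abstraction, up-to techniques and games for systems of fixpoint equations. *CONCUR*, 2020. arXiv:2003.08877.
2. V. Blondel, V. Canterini. Undecidable problems for probabilistic automata of fixed dimension. *Theory Comput. Syst.* 36, 2003.
3. M. Bodirsky, M. Mamino. Tropically convex constraint satisfaction. *Theory Comput. Syst.* 62, 2018.
4. L. Bordeaux, G. Katsirelos, N. Narodytska, M. Y. Vardi. The complexity of integer bound propagation. *J. Artif. Intell. Res.* 40, 2011.
5. X. Chen, Y. Li, M. Yannakakis. Computing a fixed point of contraction maps in polynomial queries. *STOC*, 2024. arXiv:2403.19911.
6. A. Costan, S. Gaubert, E. Goubault, M. Martel, S. Putot. A policy iteration algorithm for computing fixed points in static analysis of programs. *CAV*, 2005.
7. P. Cousot, R. Cousot. Abstract interpretation: a unified lattice model for static analysis of programs by construction or approximation of fixpoints. *POPL*, 1977.
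8. P. Cousot, N. Halbwachs. Automatic discovery of linear restraints among variables of a program. *POPL*, 1978.
9. J. Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217, 2026.
10. J. Fearnley, R. Ibsen-Jensen, R. Savani. One-clock priced timed games are PSPACE-hard. *LICS*, 2020.
11. N. Fijalkow, E. Lefaucheux, P. Ohlmann, J. Ouaknine, A. Pouly, J. Worrell. On the Monniaux problem in abstract interpretation. *SAS*, 2019.
12. T. Gawlitza, J. Leroux, J. Reineke, H. Seidl, G. Sutre, R. Wilhelm. Polynomial precise interval analysis revisited. In *Efficient Algorithms*, LNCS 5760, 2009.
13. T. Gawlitza, D. Monniaux. Invariant generation through strategy iteration in succinctly represented control flow graphs. *Log. Methods Comput. Sci.* 8(3), 2012.
14. T. Gawlitza, H. Seidl. Precise fixpoint computation through strategy iteration. *ESOP*, 2007.
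15. T. Gawlitza, H. Seidl. Precise interval analysis vs. parity games. *FM*, 2008.
16. D. Hausmann, L. Schröder. Quasipolynomial computation of nested fixpoints. *TACAS*, 2021. arXiv:1907.07020.
17. E. Hrushovski, J. Ouaknine, A. Pouly, J. Worrell. Polynomial invariants for affine programs. *LICS*, 2018.
18. R. M. Karp. Reducibility among combinatorial problems. In *Complexity of Computer Computations*, 1972.
19. M. Minsky. *Computation: Finite and Infinite Machines*. Prentice-Hall, 1967.
20. A. Miné. The octagon abstract domain. *Higher-Order Symb. Comput.* 19, 2006.
21. D. Monniaux. On the decidability of the existence of polyhedral invariants in transition systems. *Acta Informatica* 56, 2019.
22. G. Montúfar, R. Pascanu, K. Cho, Y. Bengio. On the number of linear regions of deep neural networks. *NIPS*, 2014.
23. S. Sankaranarayanan, H. Sipma, Z. Manna. Scalable analysis of linear systems using mathematical programming. *VMCAI*, 2005.
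24. A. Schrijver. *Theory of Linear and Integer Programming*. Wiley, 1986.
25. Z. Su, D. Wagner. A class of polynomially solvable range constraints for interval analysis without widenings. *Theor. Comput. Sci.* 345, 2005.

## A Proofs for Section 3 (Programs as Systems of Fixpoint Equations)

**Proof of Lemma 3.4.** Satisfiability of Boolean combinations of linear inequalities with integer coefficients is in NP, over $\mathbb Z$ and over $\mathbb R$ [24]. We reduce to this problem non-deterministically.

*Boxes.* Guess which locations have an empty box, and which bounds of the other boxes are infinite. The box at $\mathit{init}$ must be $D^k$ and the one at $\mathit{err}$ must be empty. The finite bounds $l_i\le u_i$ are the unknowns.

After an assignment, the upper bound of the assigned variable is
$$c_0+\sum_{c_j>0}c_ju_j+\sum_{c_j<0}c_jl_j,$$
and dually for its lower bound. A guard $x_i\le x_j+c$ with $i\ne j$ gives the empty set if $l_i>u_j+c$. Otherwise it changes $u_i$ to $\min(u_i,u_j+c)$ and $l_j$ to $\max(l_j,l_i-c)$. The remaining guards are simpler. So each inclusion required by (1) is a Boolean combination of linear inequalities of polynomial size.

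*Zones.* Add a variable $x_0=0$ and view a zone as a weighted graph on $x_0,\dots,x_k$. Guess the edges of each graph and take the weights as unknowns.

In a difference program, substituting an assignment into a difference constraint gives another difference constraint. Thus each inclusion in (1) consists of polynomially many implications of a difference constraint by a zone, possibly intersected with a guard. Such an implication holds iff the graph has a negative simple cycle, or a simple path (possibly empty) between the two variables whose weight is at most the required bound. Emptiness at $\mathit{err}$ is also witnessed by a negative simple cycle. Guessing these paths and cycles leaves a system of linear inequalities. ∎

## B Proofs for Section 4 (Intervals)

**Proof of Lemma 4.2.** Write $\boldsymbol a'=(a_2,\dots,a_n)$ and define
$$\delta_{()}(t)=|t|,\qquad \delta_{\boldsymbol a}(t)=\delta_{\boldsymbol a'}(|t|-a_1).$$
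This function is non-negative, non-expansive and integer-valued on integers. For all real $m,t,c$ we have
$$S_c(m+t,\ m-t)=\big(m+(|t|-c),\ m-(|t|-c)\big).\tag{3}$$
By induction on $n$ it follows that $G_{\boldsymbol a}(m+t,m-t)=m+\delta_{\boldsymbol a}(t)$. Taking $m=t=x$ gives the formula for $F_{\boldsymbol a}$.

We also determine the zeros by induction. For $n=0$ the only zero is $0$. For $n>0$, we have $\delta_{\boldsymbol a}(x)=0$ iff $|x|\in a_1+\mathrm{Sum}(\boldsymbol a')$. By steepness all elements of this set are positive, so the zeros are these elements and their negatives. Since $\mathrm{Sum}(\boldsymbol a')$ is closed under negation, the zeros form exactly $\mathrm{Sum}(\boldsymbol a)$. ∎

**Proof of Theorem 4.3.** Both tuples are steep, since
$$b_i-\sum_{j>i}b_j=W>0,\qquad a_i-\sum_{j>i}a_j=W+w_i-\sum_{j>i}w_j>0.$$

If $\sum_i\varepsilon_iw_i=0$, then $\sum_i\varepsilon_ia_i=\sum_i\varepsilon_ib_i$ belongs to $Z$. Conversely, suppose that $\sum_i\varepsilon_ia_i=\sum_i\varepsilon'_ib_i$. Then
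$$\Big|\sum_i\varepsilon_ib_i-\sum_i\varepsilon'_ib_i\Big|=\Big|\sum_i\varepsilon_iw_i\Big|\le W.$$
Distinct sign vectors give distinct odd multiples of $W$ as sums of the $b_i$, and these differ by at least $2W$. Hence $\boldsymbol\varepsilon=\boldsymbol\varepsilon'$ and $\sum_i\varepsilon_iw_i=0$.

The element $-\infty$ is not a pre-fixpoint of (2). By Lemma 4.2, a finite $x$ is a pre-fixpoint iff $x\ge-N$ and $x\in Z$. The set $Z$ lies in $[-N,N]$ and is closed under negation. So the least pre-fixpoint is $\min Z\in[-N,0]$ if $Z\neq\emptyset$, and $+\infty$ otherwise. ∎

**Proof of Corollary 4.5.** Membership in NP follows by guessing an argument of each maximum. For hardness, negate all variables, so that the available constraints become $x=\pm1$, $x\ge y+z$ and $x\ge\min(y,z)$. These also express $x\ge y$ and $x\ge\max(y,z)$.

Write the right-hand side of (2) as a circuit of polynomial size, computing its constants from $\pm1$ by additions. Give each gate a variable, required to be at least the gate applied to the variables of its arguments. Require also that $x$ be at least the output variable. By monotonicity, the constraints are satisfiable over $\mathbb Q$ iff (2) has a rational pre-fixpoint. By Theorem 4.3 this holds iff $\boldsymbol w$ is balanced. ∎

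**Proof of Theorem 4.6.** The upper bounds are Lemma 3.4.

(1) The program $\Pi_{\boldsymbol w}$ has the required form and is computable in polynomial time.

Suppose that $\boldsymbol w$ is balanced, and let $z=\min Z\in[-N,0]$. Attach the box $p\le z$ to the loop head. It contains the states produced by $p:=-N$ and is disjoint from the guard $p\ge1$. After the next two assignments we have $p\le2z$ and $q\le0$. Propagate the upper bounds through both branches, using Example 3.3 for each copy of `Sort`. At the ends of the branches we obtain
$$p\le G_{\boldsymbol a}(2z,0)=z\qquad\text{and}\qquad p\le G_{\boldsymbol b}(2z,0)=z.$$
So these boxes, which have integer bounds, form an invariant that is empty at $\mathit{err}$.

Suppose that $\boldsymbol w$ is not balanced. An iteration starting with an integer value $p=x$ can end with $p=F_{\boldsymbol a}(x)$ or with $p=F_{\boldsymbol b}(x)$. Both are integers, and since $Z=\emptyset$ one of them is at least $x+1$. Choosing such a branch each time leads to $\mathit{err}$.

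(2) Replace the assignment $p:=p+p$ by the following fragment, obtaining a difference program.

```
r := p;  q := 0;
repeat any number of times {
  either { p := p + 1; q := q + 1 } or { p := p - 1; q := q - 1 }
};
assume q <= r
```

From an integer value $p=x$, the fragment can move $q$ to $x$ and end with $p=2x$. So the program is still unsafe when $\boldsymbol w$ is not balanced.

When $\boldsymbol w$ is balanced, the fragment starts with $p\le z$. Attach the zone $r\le z,\ p-q\le z$ to the head of the inner loop. Between the two assignments of a branch, use $z+1$ or $z-1$, respectively, as the bound on $p-q$. After the guard we have
$$p\le q+z\le r+z\le2z.$$
The rest of the invariant is as in (1). ∎

**Proof of Corollary 4.7.** Such an algorithm accepts $\Pi_{\boldsymbol w}$ iff $\boldsymbol w$ is balanced. Likewise, since every provable program is safe, a domain containing the boxes with integer bounds proves $\Pi_{\boldsymbol w}$ iff $\boldsymbol w$ is balanced. ∎

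## C Proofs for Section 5 (A Dichotomy for Equations over the Reals)

**Proof of Theorem 5.3(1).** The function $\boldsymbol f\colon[0,1]^m\to[0,1]^m$ is monotone and non-expansive, and it can be evaluated at rational points in polynomial time.

Regard the values of the gates as further unknowns. Choosing an affine piece for each gate, including the truncations, determines a polytope, which we call a *cell*. Every $\boldsymbol x\in[0,1]^m$, together with its gate values, lies in some cell. Each cell has a description of polynomial size.

The standard size and sensitivity bounds for linear programs [24, Chapter 10] give an efficiently computable integer $K$, with polynomially many bits, such that every non-empty cell has the following properties.

- (a) The minimum of $\|\boldsymbol f(\boldsymbol x)-\boldsymbol x\|$ on the cell is either $0$ or greater than $1/K$.
- (b) If it is $0$, each $\boldsymbol x$ in the cell is within $K\|\boldsymbol f(\boldsymbol x)-\boldsymbol x\|$ of a fixpoint of $\boldsymbol f$.
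- (c) The vertices of the polytope of fixpoints in the cell have denominators at most $K$.

The solution $\boldsymbol s$ is the unique minimiser of $\sum_ix_i$ among the fixpoints in a cell containing it. By (c), its denominators are at most $K$.

Let $\varepsilon=1/(8K^3)$ and let $\boldsymbol s_\varepsilon$ be the unique fixpoint of the monotone contraction $(1-\varepsilon)\boldsymbol f$. Since $\boldsymbol s$ is a pre-fixpoint of this function, $\boldsymbol s_\varepsilon\le\boldsymbol s$. Moreover $\|\boldsymbol f(\boldsymbol s_\varepsilon)-\boldsymbol s_\varepsilon\|\le\varepsilon$. By (a) and (b), some fixpoint $\boldsymbol x^*$ of $\boldsymbol f$ is within $K\varepsilon$ of $\boldsymbol s_\varepsilon$. From $\boldsymbol s_\varepsilon\le\boldsymbol s\le\boldsymbol x^*$ we obtain $\|\boldsymbol s-\boldsymbol s_\varepsilon\|\le K\varepsilon$.

Use Theorem 5.2 to find $\boldsymbol y$ with $\|(1-\varepsilon)\boldsymbol f(\boldsymbol y)-\boldsymbol y\|\le\varepsilon^2$. Then $\|\boldsymbol y-\boldsymbol s_\varepsilon\|\le\varepsilon$, and so $\|\boldsymbol y-\boldsymbol s\|\le1/(4K^2)$. Distinct fractions with denominators at most $K$ differ by at least $1/K^2$. Hence continued fractions recover $\boldsymbol s$ from $\boldsymbol y$ in polynomial time. ∎

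**Proof of Theorem 5.3(2).** We have $s_1\le\frac12$ iff some cell contains a fixpoint with $x_1\le\frac12$. This gives membership in NP. For hardness we construct an approximate doubling gate and use it in (2).

*An expanding gate.* Let $g\in\mathcal O$ fail to be non-expansive. By monotonicity, the coefficients of its affine pieces are non-negative. If they summed to at most $1$ on every piece, then $g$ would be non-expansive, as one sees by subdividing a segment. So on some piece they sum to $\lambda>1$.

Choose a rational point $\boldsymbol c$ in the interior of that piece. The function
$$h(t)=g(c_1+t,\dots,c_k+t)-g(\boldsymbol c)$$
is computed by a circuit and equals $\lambda t$ near $0$. Hence a fixed iterate $H$ of $h$ satisfies $H(t)=\Lambda t$ for $|t|\le\kappa$, where $\Lambda>2$ and $0<\kappa\le\frac12$ are rationals depending only on $\mathcal O$.

Given $\boldsymbol w$, define $\boldsymbol a,\boldsymbol b,N$ as in §4.2. We describe the circuit in units of $\sigma=\kappa/N$: in the actual circuit, all constants and shifts outside $H$ are multiplied by $\sigma$. In these units, $H$ computes $y=\Lambda x$ for $x\in[-N,N]$.

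*Averaging.* Let $R=\Lambda N+1$. Choose $m=O(\log N)$ such that $\eta=R/2^m\le1/24$. Let $p,q\in[-R,R]$ and apply the folds $S_{R/2},S_{R/4},\dots,S_{R/2^m}$ to $(p,q)$. By (3), each fold preserves the mean and halves the bound on the distance from it. So the first component of the result, denoted $A(p,q)$, is within $\eta$ of $(p+q)/2$.

*Doubling.* Let $\beta_1,\dots,\beta_m$ be the first $m$ binary digits of $2/\Lambda\in(0,1)$. Define
$$v_{m+1}=0,\qquad v_j=A(v_{j+1},\ \beta_jy)\quad\text{for } j=m,\dots,1,$$
where $\beta_jy$ is either $y$ or the constant $0$. With exact averages, all $v_j$ would lie in $[-\Lambda N,\Lambda N]$, and $v_1$ would be $\sum_j\beta_j2^{-j}y$.

Each stage halves the previous error and adds at most $\eta$. By induction, the error is at most $2\eta$ and all arguments of $A$ lie in $[-R,R]$. Therefore
$$|v_1-2x|\le2\eta+2^{-m}|y|\le3\eta\le\tfrac18.$$
So $u(x)=v_1-\frac18$ satisfies $2x-\frac14\le u(x)\le2x$ on $[-N,N]$.

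*The equation.* Put
$$\widetilde F(x)=\max\big(G_{\boldsymbol a}(u(x),0),\ G_{\boldsymbol b}(u(x),0)\big),\qquad \delta=\max(\delta_{\boldsymbol a},\delta_{\boldsymbol b}).$$
Since $G_{\boldsymbol a}$ and $G_{\boldsymbol b}$ are monotone and non-expansive, Lemma 4.2 gives
$$x+\delta(x)-\tfrac14\ \le\ \widetilde F(x)\ \le\ x+\delta(x)\qquad\text{for }x\in[-N,N].$$
Let $\Phi$ be $\widetilde F$ with both its argument and its result truncated to $[-N,N]$. It is monotone and has a circuit of polynomial size.

If $\boldsymbol w$ is balanced, then $\min Z\le0$ is a pre-fixpoint of $\Phi$. Otherwise $\delta\ge1$ on the integers, and so $\delta\ge\frac12$ everywhere by non-expansiveness. In that case $\Phi(x)>x$ for all $x<N$, and the only fixpoint is $N$.

The change of variable $x\mapsto\frac12+\sigma x$ turns $x=_\mu\Phi(x)$ into an $\mathcal O$-system. Its solution is at most $\frac12$ if $\boldsymbol w$ is balanced, and equals $\frac12+\kappa$ otherwise. ∎

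## D Proofs for Section 6 (Convex Polyhedra)

**Proof of Theorem 6.1.** It suffices to show that $\Pi_M$ is unsafe if $M$ reaches $\mathit{rej}$, and provable by polyhedra if $M$ reaches $\mathit{acc}$. A *configuration* consists of a main location and a vector $v=(x,y,X,Y,e)\in\mathbb R^5$.

*Reachable configurations.* By induction, every reachable configuration has integer entries and satisfies $X=x^2$, $Y=y^2$ and $e\ge0$. Moreover, $e=0$ iff all leave steps so far were taken with $x=0$.

Suppose the program enters the rule $(s,d,r,a,s')$ with $x=n$ and repeats $j$ times. Then
$$x=n-r-dj,\qquad y=r+aj.\tag{4}$$
So $x=0$ iff $n=dj+r$, and in that case $y$ is the next register value of $M$. Consequently, a state $s$ is reachable with $e=0$ and $x=n$ iff $(s,n)$ occurs in the run of $M$. In particular, $\Pi_M$ is unsafe if $M$ reaches $\mathit{rej}$.

From now on assume that $M$ reaches $\mathit{acc}$. We cover all but finitely many reachable configurations by two polyhedra.

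*Large penalties.* Let $\langle v\rangle=\max(1,|x|,|y|,|X|,|Y|)$. Since $a,d,r\le3$, each step $v\mapsto v'$ satisfies $\langle v'\rangle\le16\langle v\rangle$, for every real $v$. Define the polyhedron
$$C=\{v\mid e\ge2\langle v\rangle\}.$$
For $v\in C$ and any step,
$$e'\ \ge\ 32\,(e-\langle v\rangle)\ \ge\ 32\langle v\rangle\ \ge\ 2\langle v'\rangle.$$
So every step maps $C$ into $C$.

*Long repetitions.* Define the polyhedron
$$T=\{v\mid e=0,\quad 1\le-x\le X,\quad 0\le y\le-4x,\quad 0\le Y\le12X\}.$$
A repeat step maps $T$ into $T$. Indeed, $e'=0$, $-x'\ge1$ and $y',Y'\ge0$ are clear. Using $X'\ge X-2x+1$ in the last line, we also have
$$\begin{aligned}
X'&=X-2dx+d^2\ \ge\ -x+d=-x',\\
y'&=y+a\ \le\ -4x+3\ \le\ -4x',\\
Y'&=Y+2ay+a^2\ \le\ 12X-24x+9\ \le\ 12X'.
\end{aligned}$$
A leave step maps $T$ into $C$, because $e'=32X$ and $\langle v'\rangle=\max(1,y,Y)\le12X$.

Call a configuration *covered* if its vector lies in $C$, or if its location is a rule and its vector lies in $T$. We have shown that all successors of a covered configuration are covered.

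*Only finitely many reachable configurations are uncovered.* First consider those with $e=0$. The run of $M$ is finite, so finitely many of them are at states. Those at rules are given by (4), for finitely many values of $n$. For fixed $n$ and a fixed rule, as $j\to\infty$ we have
$$x\to-\infty,\qquad \frac{y}{-x}\to\frac ad\le3,\qquad \frac YX\to\frac{a^2}{d^2}\le9.$$
Since also $X=x^2\ge-x$, the vector lies in $T$ for all large $j$. So the set $U$ of uncovered reachable configurations with $e=0$ is finite.

Now take an execution ending in an uncovered configuration with $e>0$. All its configurations are uncovered. Hence the first one with $e>0$ is among the finitely many successors of members of $U$. From there on, each step multiplies $e$ by at least $32$, because $X=x^2\ge0$. Each step therefore at least doubles $e/\langle v\rangle$. As long as the configuration is uncovered, this ratio stays below $2$, so the number of further steps is uniformly bounded. The program is finitely branching, and the claim follows.

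*The invariant.* For a main location $\ell$, let $J_\ell$ be the set of vectors that are reachable or covered at $\ell$. Each step from $\ell$ to $\ell'$ maps $J_\ell$ into $J_{\ell'}$. By the claim, $J_\ell$ is the union of $C$, possibly $T$, and finitely many integer points.

Let $P_\ell$ be the closed convex hull of $J_\ell$. This is a rational polyhedron: by the Minkowski–Weyl theorem, it is generated by the finitely many points and rays that generate the parts of the union. Steps are affine maps, so a step from $\ell$ to $\ell'$ maps $P_\ell$ into $P_{\ell'}$. At the locations inside a step, and during initialisation, take the affine images of the preceding polyhedra.

Since $M$ does not reach $\mathit{rej}$, all vectors reachable there have $e\ge1$. All vectors in $C$ have $e\ge2$. Hence $e\ge1$ holds throughout $P_{\mathit{rej}}$, and we can attach the empty polyhedron to $\mathit{err}$. This is an invariant over $\mathbb R$, and its integer points form an invariant over $\mathbb Z$. ∎
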